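# Nevanlinna–Pick Interpolation in the Ball is Undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is shown that, for $n\ge2$, no algorithm decides whether finitely many matrix values can be interpolated by a contractive analytic function on the unit ball of $\mathbb C^n$. This holds with fixed nodes, a fixed matrix size and Gaussian rational data. The main step is a universality theorem: every Carathéodory problem on the disc with values in a prescribed subspace of matrices is equivalent to a Nevanlinna–Pick problem on the ball of $\mathbb C^2$. The scalar Carathéodory and Nevanlinna–Pick problems are proved undecidable in all balls of sufficiently large dimension.

---

In [AP], Arias and Popescu proved a Nevanlinna–Pick theorem for the noncommutative analytic Toeplitz algebra (see also [DP]) and drew the following consequence for the open unit ball $\mathbb B_n$ of $\mathbb C^n$. Let $\lambda_1,\dots,\lambda_k\in\mathbb B_n$ be distinct, and let $W_1,\dots,W_k$ be matrices such that
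$$\left[\frac{I-W_iW_j^*}{1-\langle\lambda_i,\lambda_j\rangle}\right]_{i,j=1}^k\ge0.\tag{1}$$
Then there is an analytic function $F$ on $\mathbb B_n$ with
$$\sup_{z\in\mathbb B_n}\|F(z)\|\le1,\qquad F(\lambda_j)=W_j,\quad j=1,\dots,k.\tag{2}$$
For $n=1$, condition (1) is also necessary. For $n\ge2$ it is not, and a weaker, necessary condition is recorded in [AP]. It is natural to look for a finite test, between the two, that characterizes the solvability of the *Pick problem* (2).

Such a test exists on the bidisc. There Agler's theorem reduces the scalar and matrix problems to finite semidefinite programs (see [AM], [BT]), and Cole and Wermer showed that the solvable data form a semialgebraic set (see [So]). On the ball, Kosiński and Zwonek [KZ] solved the scalar three-point problem. For general data there are duality results ([CLW], [AT], [BDS]), but these quantify over infinite-dimensional families of measures or functions.

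We will prove that there is no finite test on the ball. Let $\mathcal R\subset\mathbb N$ be any recursively enumerable set. In Section 4 we find nodes $\lambda_1,\dots,\lambda_k\in\mathbb B_2$ and matrices $W_j(m)$ of a fixed size, over $\mathbb Q(i)$ and computable from $m$, such that
$$\text{problem (2) with the values }W_j(m)\text{ is solvable}\iff m\notin\mathcal R.$$
Thus the matrix Pick problem on $\mathbb B_n$ is decidable if and only if $n=1$. In particular, (1) cannot be replaced by any finite system of matrix inequalities computed from the data, even one with auxiliary unknowns as in Agler's theorem.

The proof has three steps. In Section 2 we show that finitely many interpolation conditions on $\mathbb B_2$ can impose a prescribed weight on part of an interpolant. In Section 3 we use weights to impose an arbitrary linear matrix inequality on a function of one variable. In Section 4 we encode Diophantine equations in such inequalities.

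Sections 5 and 6 treat scalar functions. We show that, for some fixed $n$, one cannot decide whether a polynomial is the beginning of the Taylor series of a function in the unit ball of $H^\infty(\mathbb B_n)$. The noncommutative version of this Carathéodory problem is settled by the norm of one finite matrix [AP, Corollary 2.11]. We then deduce that the scalar Pick problem on $\mathbb B_{n+2}$, with algebraic data, is undecidable. Our $n$ is large, and we do not settle the scalar problem in low dimensions.

## 1. Notation and preliminary results

We write $\mathbb D=\mathbb B_1$, $\mathbb T=\partial\mathbb D$, $\mathbb S=\partial\mathbb B_2$, $\mathbb K=\mathbb Q(i)$ and $\operatorname{Re}X=(X+X^*)/2$. Integrals over $\mathbb T$ and $\mathbb S$ are normalized. A *Schur function* is an analytic function whose values are contractive matrices. The matrices may be rectangular, since bordering by zeros does not affect solvability.

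The homogeneous part of degree $j$ of $F$ is $F_{[j]}$, and the *$k$-jet* of $F$ is $\sum_{j\le k}F_{[j]}$. In estimates, $c$ and $C$ are positive constants that may change from line to line.

By Parseval's identity, a Schur function $\sum G_j\zeta^j$ on $\mathbb D$ satisfies
$$\sum G_j^*G_j\le I,\qquad \sum G_jG_j^*\le I.\tag{1.1}$$
By the Herglotz representation,
$$A+2\operatorname{Re}\sum_{j\ge1}X_j\zeta^j\ge0\ \text{ on }\mathbb D\quad\Longrightarrow\quad\|X_j\|\le\|A\|.\tag{1.2}$$
Gaussian elimination and the four-square theorem factor any positive definite matrix over $\mathbb K$, effectively, as $YY^*$, where $Y$ is over $\mathbb K$ and has twice as many columns as rows.

Recall that a scalar Schur function on $\mathbb D$ that agrees with a Blaschke product of degree $b$ at $b+1$ points, counted with multiplicity, is equal to it.

**Lemma 1.1.** *Let $G_0$ be a matrix polynomial of degree at most $b$ that is isometric on $\mathbb T$, or coisometric on $\mathbb T$. If a Schur function $G$ agrees with $G_0$ at $b+1$ points of $\mathbb D$, counted with multiplicity, then $G=G_0$.*

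*Proof.* By transposition, assume that $G_0$ is isometric. For a unit vector $x$, the Schur function $\langle\zeta^bG_0(1/\bar\zeta)^*G(\zeta)x,x\rangle$ agrees with $\zeta^b$ at $b+1$ points, so it equals $\zeta^b$. Hence $\langle Gx,G_0x\rangle=1$ a.e. on $\mathbb T$, and $Gx=G_0x$. ∎

**Proposition 1.2.** *The unsolvable Pick problems with algebraic data form a recursively enumerable set.*

*Proof.* Problem (2) is solvable if and only if, for every $l\ge1$, there is a polynomial Schur function $P$ of degree at most $l$ with
$$\|P(\lambda_j)-W_j\|\le l^{-1}(1-|\lambda_j|)^{-2}\quad\text{for all }j.$$
Fejér means give one implication and Montel's theorem gives the other. For each $l$, the condition is decidable by Tarski's decision procedure for the real field [T]. ∎

Throughout, $\mathcal R\subset\mathbb N$ is a fixed recursively enumerable set. We use two descriptions of it.

- (Davis–Putnam–Robinson–Matiyasevich [Ma].) There is a polynomial $U$ with integer coefficients such that $m\in\mathcal R$ if and only if $U(m,a_1,\dots,a_k)=0$ for some $a\in\mathbb Z^k$.
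- (Minsky [Mi, Chapter 14].) There is a two-counter machine that, started with counters $(2^m,0)$, halts if and only if $m\in\mathcal R$.

Such a machine has finitely many states. Each state other than the halting state either increments one counter, or tests one counter for zero and decrements it if it is positive. The next state depends only on the present state and the outcome of the test.

## 2. Weighted interpolation in $\mathbb B_2$

Let $W$ be a Hermitian $q\times q$ matrix of polynomials in $z,\bar z$, homogeneous of bidegree $(N,N)$ and positive definite on $\mathbb S$. For an analytic matrix function $g$ on $\mathbb B_2$ with $q$ columns, write $g\prec W$ if
$$g(\zeta z)^*g(\zeta z)\le W(z),\qquad z\in\mathbb S,\ \zeta\in\mathbb D.$$
Let $\mathcal H_j^q$ be the space of rows of $q$ homogeneous polynomials of degree $j$ on $\mathbb C^2$, with inner product $(j+1)\int_{\mathbb S}ff'^*$. Its reproducing kernel is $\langle z,w\rangle^jI$. Put $q'=2q(N+1)$.

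**Lemma 2.1.** *Suppose that $\sup_{\mathbb S}\|W-I\|$ is smaller than a certain positive number depending only on $q$ and $N$. Then there is a $q\times q'$ matrix $B$ of homogeneous polynomials of degree $N$, of rank $q$ at every $z\ne0$, such that*
$$\sum_i s_i^*s_i=B^*WB$$
*for every orthonormal basis $\{s_i\}$ of the subspace $\mathcal H_N^qB$ of $\mathcal H_{2N}^{q'}$. If $W$ is over $\mathbb K$, then $B$ can be computed over $\mathbb K$.*

*Proof.* The coefficient matrix of $W$ is close to that of $|z|^{2N}I$. Hence $W=\sum f_i^*f_i$, where $\{f_i\}$ is an orthonormal basis of $\mathcal H_N^q$ for an inner product $[\cdot,\cdot]$ close to the standard one.

To each Hermitian matrix $\Omega$ of bidegree $(N,N)$ associate the form $(2N+1)\int_{\mathbb S}f\Omega f'^*$ on $\mathcal H_N^q$. If the form vanishes, then $\int\operatorname{tr}\Omega^2=0$. The correspondence is therefore injective, and a dimension count shows that every Hermitian form arises.

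The matrix $\Omega$ that gives $[\cdot,\cdot]$ is close to $\frac{N+1}{2N+1}|z|^{2N}I$, so its coefficient matrix is positive definite. Factoring that matrix gives $\Omega=BB^*$. Then $\{f_iB\}$ is an orthonormal basis of $\mathcal H_N^qB$, and $\sum s_i^*s_i$ does not depend on the orthonormal basis. Finally, $\Omega$ is obtained from $W$ by linear algebra over $\mathbb K$. ∎

Fix such $W$ and $B$. Cramer's rule gives a matrix $V$, homogeneous of degree $qN$, whose columns span $\ker B(z)$ for every $z\ne0$. Let $\Theta(z)=I_{q'}\otimes z^{\otimes2N}$, which is an isometry for $z\in\mathbb S$. Let $\Pi$ be the orthogonal projection onto the span of the columns of all the matrices $\Theta(z)V(z)$. It is over $\mathbb K$ if $B$ is. We claim that
$$\Theta^*\Pi\Theta=I-B^*WB\quad\text{on }\mathbb S.\tag{2.1}$$

Indeed, $y\mapsto y\Theta$ is a coisometry from the constant rows onto $\mathcal H_{2N}^{q'}$, and $y\Pi=0$ if and only if $y\Theta V=0$. Hence $\Theta^*(I-\Pi)\Theta=\sum s_i^*s_i$ for an orthonormal basis of $\{s\in\mathcal H_{2N}^{q'}:sV=0\}$. An analytic row $s$ with $sV=0$ has the form $fB$, where $f$ is analytic off the origin, and hence also at the origin by Hartogs' theorem. So this space is $\mathcal H_N^qB$, and (2.1) follows from Lemma 2.1.

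Let $\Lambda\subset\mathbb B_2$ be any set containing $2N+1$ nonzero points on each of $(q+2)N+1$ complex lines through the origin.

**Proposition 2.2.** (i) *If $g\prec W$, then $F_g=\begin{bmatrix}\Pi\Theta\\ gB\end{bmatrix}$ is a Schur function.*

(ii) *If $F=\begin{bmatrix}F'\\ \Gamma\end{bmatrix}$ is a Schur function and $F'_{[2N]}V=\Theta V$, then $\Gamma=gB$ for some $g\prec W$.*

(iii) *If $F'$ is a Schur function and $F'=\Pi\Theta$ on $\Lambda$, then $F'_{[2N]}V=\Theta V$.*

*Proof.* Part (i) follows from (2.1) and homogeneity.

For (ii), let $z\in\mathbb S$, $x\in\ker B(z)$ and $y=\Theta(z)x\oplus0$. Since $|y|=|x|$, the first inequality in (1.1) gives $\Gamma(\zeta z)x=0$ and $F_{[2N]}(z)x=y$. Therefore $F_{[2N]}(z)^*y=x$, and the second inequality gives $F_{[j]}(z)^*y=0$ for $j\ne2N$.

It follows that $\Gamma=gB$ with $g$ analytic, and that every homogeneous part $Y$ of $F'-\Theta$ satisfies $(\Theta V)(z)^*Y(z)=0$ on $\mathbb S$. By homogeneity this holds on $\mathbb C^2$. Polarization gives $(\Theta V)(w)^*Y(z)=0$ for all $z,w$. Thus $\Pi F'=\Pi\Theta$. Now $F^*F\le I$ and (2.1) yield
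$$|\zeta|^{2N}B(z)^*g(\zeta z)^*g(\zeta z)B(z)\le B(z)^*W(z)B(z)+(1-|\zeta|^{4N})I.$$
Since $B(z)$ is onto, $\limsup_{|\zeta|\to1}\|g(\zeta z)W(z)^{-1/2}\|\le1$. The maximum principle gives $g\prec W$.

For (iii), take $z\in\mathbb S$ on one of the lines and a unit vector $x\in\ker B(z)$. Lemma 1.1 gives $F'(\zeta z)x=\zeta^{2N}\Theta(z)x$. So $F'_{[2N]}V-\Theta V$, which is homogeneous of degree $(q+2)N$, vanishes on more than $(q+2)N$ lines. Hence it is zero. ∎

## 3. Universality of the Pick problem

Let $S\subset M_d$ be a nonzero complex subspace, let $A_0\in M_d$ be Hermitian, and let $A_1\in S$. The *structured problem* $(S,A_0,A_1)$, of size $d$, asks for an analytic function $X:\mathbb D\to S$ such that
$$X(0)=0,\qquad X'(0)=A_1,\qquad A_0+2\operatorname{Re}X(\zeta)\ge0\quad(\zeta\in\mathbb D).$$

We first build a weight that encodes the last inequality. Let $C_1,\dots,C_\nu$ be a basis of $S$. Assume that $A_0$ and the $C_i$ have norm at most $1$, and put
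$$L(x)=A_0+2\operatorname{Re}\sum x_iC_i,\qquad x\otimes I=[x_1I_{d+1},\dots,x_\nu I_{d+1}].$$
Let $E=E(\omega)$ be the $d\times(d+1)$ matrix whose entries, in some order, are $\omega^{3^i}$, $1\le i\le d(d+1)$. Put $l=(d+1)3^{d(d+1)}+1$ and $b=8l$.

Fix $0\le\kappa\le1$ and a small $\varepsilon>0$. For $z\in\mathbb S$, let $u=z_2\bar z_1$ and $\omega=(u/|u|)^8$, and define
$$\sigma=|z_1|^2|z_2|^{2b-4},\qquad\rho=|u|^{2b-12}|\omega^l-1|^2+\sigma,\qquad\beta=\frac{\varepsilon^2\kappa}{1-\varepsilon^2\kappa},$$
$$p=\varepsilon^2|u|^{2b-6}E^*A_0E+(\varepsilon\rho+\beta|z_2|^{2b})I,\qquad K=\varepsilon|z_1|^{2b}|u|^{b-6}\begin{bmatrix}E^*C_1E\\ \vdots\\ E^*C_\nu E\end{bmatrix},$$
$$W=\begin{bmatrix}I+p+K^*K&K^*\\ K&I\end{bmatrix}.$$
The entries of $W$ are polynomials in $u^8,\bar u^8,|z_1|^2,|z_2|^2$. After inserting powers of $|z|^2$, we regard $W$ as homogeneous of bidegree $(N,N)$, where $N\ge b$ depends only on $d$. Since $W=I+O(\varepsilon)$ on $\mathbb S$, Section 2 applies when $\varepsilon$ is small in terms of $d$.

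Let $g=[g_0,g_1]$ have $d+1$ rows, with $g_0$ square, and set $\Xi=I-g_0(\zeta z)+g_1(\zeta z)K(z)$. Then
$$gW^{-1}g^*=(I-\Xi)(I+p)^{-1}(I-\Xi)^*+g_1g_1^*.$$
Writing $I-\Xi=(I+p)-(p+\Xi)$, we see that $g\prec W$ if and only if
$$p+2\operatorname{Re}\Xi\ \ge\ g_1g_1^*+(p+\Xi)(I+p)^{-1}(p+\Xi)^*.\tag{3.1}$$
Here $g$ is evaluated at $\zeta z$, and $p,K$ at $z$.

**Proposition 3.1.** *Let $\psi(z_2)=1+O(z_2^4)$ be a polynomial, and let $\varepsilon$ be small in terms of $d$ and $\psi$.*

(i) *Let $h=\sum_{j\ge1}h_j\zeta^j$, where $h_j\in\mathbb C^\nu$, $|h_j|\le1$ and $|h_1|^2\le\kappa$. If $L(h)\ge0$ on $\mathbb D$, then*
$$[I,\ \varepsilon z_2^b\,x\otimes I]\prec W,\qquad\text{where}\quad x=h_1+\psi(z_2)\sum_{j\ge2}h_jz_1^{b(j-1)}.$$

(ii) *Let $g\prec W$ and $g(0)=[I,0]$. Then, for each $j\ge1$, the coefficient of $z_1^{b(j-1)}z_2^b$ in $g_1$ has the form $\varepsilon h_j\otimes I$. The function $h=\sum h_j\zeta^j$ is analytic on $\mathbb D$ and satisfies $L(h)\ge0$.*

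*Proof.* (i) On the line $z_2=0$ we have $g=[I,0]$ and $W=I$. On every other line through the origin, $g$ is analytic across the sphere. By the maximum principle, it suffices to check (3.1) for $\zeta=1$ and $z_2\ne0$. Since $1-|z_1|^b\ge|z_2|^2$,
$$|h(z_1^b)|\le|z_2|^{-2},\qquad|z_1^bx-h(z_1^b)|\le C|z_2|^2,\qquad|x|^2\le\kappa+C|z_1|^2|z_2|^{-4}.$$
Moreover,
$$\Xi=\varepsilon^2|u|^{2b-6}\,\omega^l\,E^*\Big(\sum z_1^bx_iC_i\Big)E.$$
Replacing $\omega^lz_1^bx$ here by $h(z_1^b)$ makes an error of norm at most
$$C\varepsilon^2|u|^{2b-6}\big(|z_2|^{-2}|\omega^l-1|+|z_2|^2\big)\le C\varepsilon^2\rho.$$
For the last step, apply $2st\le s^2+t^2$ to $s=|u|^{b-6}|\omega^l-1|$ and $t=|u|^b|z_2|^{-2}$. Put $\beta'=\beta|z_2|^{2b}$. Since $E^*L(h(z_1^b))E\ge0$, the left side of (3.1) is at least
$$(\beta'+\varepsilon\rho-C\varepsilon^2\rho)I.$$

On the other hand, $A_0=L(h(0))\ge0$, so $p\ge\beta'I$. Also $\|p+\Xi-\beta'I\|\le C\varepsilon|z_1|^2|z_2|^{2b-12}$. The right side of (3.1) is therefore at most
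$$\Big(\varepsilon^2\kappa|z_2|^{2b}+\frac{\beta'^2}{1+\beta'}+C\varepsilon^2\sigma\Big)I\le(\beta'+C\varepsilon^2\rho)I,$$
because $\varepsilon^2\kappa|z_2|^{2b}=\beta'/(1+\beta)\le\beta'/(1+\beta')$. This proves (3.1) for small $\varepsilon$.

(ii) The weight is invariant under $z_2\mapsto e^{\pi i/4}z_2$. After averaging, we may assume that only powers of $z_2^8$ occur in $g$. The coefficients in question are unchanged.

We have $\Xi=0$ at $\zeta=0$, and $p+2\operatorname{Re}\Xi\ge g_1g_1^*$. Taking means in $\zeta$, and using (1.2), we obtain for $j\ge1$
$$\|(g_1)_{[j]}(z)\|^2\le\|p(z)\|,\qquad\|(g_1)_{[j]}(z)K(z)-(g_0)_{[j]}(z)\|\le\|p(z)\|.$$
Take $z=(\sqrt{1-r^2},r\tau)$ with $\tau^b=1$. Then $\omega=\tau^8$, $\rho=O(r^{2b-4})$, $p=O(r^{2b-6})$ and $K=O(r^{b-6})$. Hence $(g_1)_{[j]}=O(r^{b-3})$, which forces $z_2^b$ to divide $g_1$. Then $(g_0)_{[j]}=O(r^{2b-6})$, so $z_2^{2b}$ divides $g_0-I$.

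Write $g_1=\varepsilon z_2^b[G_1,\dots,G_\nu]$ and $H_i=\zeta^bG_i(\zeta,0)$. Divide $p+2\operatorname{Re}\Xi\ge0$ by $\varepsilon^2r^{2b-6}$ and let $r\to0$. This gives
$$E^*A_0E+2\operatorname{Re}\sum H_iE^*C_iE\ge0,\qquad E=E(\omega),\quad\omega^l=1.\tag{3.2}$$

Fix $\zeta$. For a $d\times(d+1)$ matrix $E$, let $e(E)$ be its vector of signed maximal minors, so that $Ee(E)=0$. The quadratic form of (3.2) vanishes at $e(E)$, so the matrix annihilates $e(E)$. Either $e(E)=0$ or $E^*$ is injective. In both cases
$$\sum C_i^*EH_i^*e(E)=0.\tag{3.3}$$
With $E=E(\omega)$, the left side is a polynomial in $\omega$ of degree less than $l$, so it vanishes identically. As a polynomial in the entries of $E$, it has degree at most $2$ in each entry. By uniqueness of ternary expansions, (3.3) holds for all matrices $E$.

Let $e\ne0$. Then $\sum C_i^*EH_i^*e=0$ for all $E$ of rank $d$ with $Ee=0$, and by continuity for all $E$ with $Ee=0$. Taking $E=yf^*$ with $f\perp e$ and $y$ arbitrary gives $\sum(f^*H_i^*e)C_i^*=0$. Hence $f^*H_i^*e=0$ whenever $f\perp e$, and so $H_i=\tilde h_i(\zeta)I$.

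Some $E(\omega)$ with $\omega^l=1$ has rank $d$, since its maximal minors are nonzero polynomials of degree less than $l$. Thus (3.2) gives $L(\tilde h)\ge0$. The average of $\tilde h(\tau\zeta)$ over $\tau^b=1$ is $h(\zeta^b)$. ∎

**Theorem 3.2.** *For each $d$ there are a finite set $\Lambda\subset\mathbb B_2\cap\mathbb K^2$, an integer $s$, and an algorithm with the following property. It converts every structured problem of size $d$ over $\mathbb K$ into a Pick problem with nodes $\Lambda$ and values in $M_s(\mathbb K)$, and one problem is solvable if and only if the other is.*

*Proof.* Choose $\Lambda$ as in Section 2 for $q=(d^2+1)(d+1)$, with the $z_2$-axis among the lines and with $z_2\ne0$ on $\Lambda$. Put
$$\psi(z_2)=\prod_{w\in\Lambda}\big(1-(z_2/w_2)^4\big),$$
and fix a sufficiently small rational $\varepsilon$. These choices depend only on $d$.

Given $(S,A_0,A_1)$, choose the basis $C_i$ over $\mathbb K$. Multiply $A_0$ and $A_1$ by the same small positive rational number, so that $\|A_0\|\le1$ and
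$$\Big\|\sum x_iC_i\Big\|\le\max(\|A_0\|,\|A_1\|)\quad\Longrightarrow\quad|x|\le1.$$
Write $A_1=\sum\xi_iC_i$, and form $W$ with $\kappa=|\xi|^2$. At the points of $\Lambda$ prescribe the values of $F_{\hat g}$, where $\hat g=[I,\varepsilon z_2^b\,\xi\otimes I]$. Border them by zeros to a fixed size.

Suppose that the structured problem has a solution, with coordinate vector $h$ in the basis $C_i$. By (1.2), its Taylor coefficients satisfy $|h_j|\le1$. The function $g\prec W$ of Proposition 3.1(i) agrees with $\hat g$ on $\Lambda$, so $F_g$ solves the Pick problem.

Conversely, suppose that the Pick problem is solvable. Proposition 2.2 gives $g\prec W$ with $g=\hat g$ on $\Lambda$. Since $W(0,1)=(1+\beta)I\oplus I$, the polynomial $\hat g(0,\zeta)W(0,1)^{-1/2}$ is coisometric on $\mathbb T$. By Lemma 1.1, $g(0,\zeta)=\hat g(0,\zeta)$. Proposition 3.1(ii) now gives $h$ with $h(0)=0$, $h'(0)=\xi$ and $L(h)\ge0$. ∎

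## 4. Undecidability of matrix interpolation

Put $w_0=\zeta^4$, and define inductively
$$\chi_j=\operatorname{sgn}\operatorname{Im}w_{j-1}\ \text{ on }\mathbb T,\qquad w_j=2^{i\tau_j},$$
where $\tau_j\in H^2$ has $\tau_j(0)=0$ and $\operatorname{Im}\tau_j=\chi_j$ on $\mathbb T$. With $\xi_j=\operatorname{Re}\tau_j$, we have
$$\operatorname{Im}w_j=2^{-\chi_j}\sin(\xi_j\log2)\quad\text{on }\mathbb T.$$
By induction, $\chi_j$ and $\tau_j$ are odd functions of $\zeta^4$. In particular $\chi_j$ has mean zero, so $\tau_j$ exists. A nonconstant $H^2$ function takes each value on a null set, so $\operatorname{Im}w_j\ne0$ and $|\chi_{j+1}|=1$ a.e. By M. Riesz's theorem, $\tau_j\in H^p$ for all $p<\infty$. Also,
$$\int_{\mathbb T}|\tau_j|^2=2,\qquad|w_j|^2=\frac{17-15\chi_j}{8}\ \text{ on }\mathbb T.\tag{4.1}$$
Put $\lambda=\pi/\log2=4.532\ldots$

**Lemma 4.1.** *For every $(a_0,\dots,a_k)\in\mathbb Z^{k+1}$ and $\delta>0$, there is an arc of $\mathbb T$ on which $|\xi_{2i+2}-\lambda a_i|<\delta$ for $i=0,\dots,k$.*

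*Proof.* On an arc where $\chi_j$ is constant, $\xi_j$ is real analytic and nonconstant, by reflection. At an isolated jump of $\chi_j$, the function $\xi_j$ has a logarithmic singularity. It tends to $+\infty$ or to $-\infty$ according to the direction of the jump.

Suppose that $\chi_{2i+1}$ is a step function with exactly one jump on an open arc $J$. Such an arc exists for $i=0$. On one side of the jump, $\xi_{2i+1}$ is real analytic and unbounded. There $\chi_{2i+2}$ is a step function with infinitely many isolated jumps.

Two consecutive jumps have opposite directions. Between them, $\xi_{2i+2}$ is real analytic and has opposite infinite limits at the two ends. So $\xi_{2i+2}-\lambda a_i$ changes sign at an isolated zero. On a small arc $J'\subset J$ around this zero, $|\xi_{2i+2}-\lambda a_i|<\delta$ and $\chi_{2i+3}$ has exactly one jump. Continue with $J'$ and $i+1$. ∎

The next lemma adapts Richardson's use of the sine function to pass from integer to real variables [R].

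**Lemma 4.2.** *From $m$ one can compute a polynomial $Q_m(x,s)$ over $\mathbb Q$, of degree bounded independently of $m$, with the following property. For $x_i=\xi_{2i+2}$ and $s_i=\operatorname{Im}w_{2i+2}$, $0\le i\le k$, we have $Q_m(x,s)\ge0$ a.e. on $\mathbb T$ if and only if $m\notin\mathcal R$.*

*Proof.* Let $U$ be as in Section 1, and put
$$R_m(x)=\big(x_0^{\deg U}U(m,x_1/x_0,\dots,x_k/x_0)\big)^2+(2x_0-9)^2.$$
On $\lambda\mathbb Z^{k+1}$ we have $R_m\ge1$, except at the points $\lambda(1,a)$ with $U(m,a)=0$, where $R_m<1/100$. Set
$$Q_m=R_m(x)-\tfrac12+C(1+m^2+|x|^2)^C|s|^2,$$
where $C$ is a large integer independent of $m$.

Since $|s_i|\ge\frac12|\sin(x_i\log2)|$, the point $x'\in\lambda\mathbb Z^{k+1}$ nearest to $x$ satisfies $|x-x'|\le C_1|s|$. By the mean value theorem,
$$|R_m(x)-R_m(x')|\le C_2(1+m^2+|x|^2)^{C_2}|s|\le\tfrac12+C(1+m^2+|x|^2)^C|s|^2.$$
So $Q_m\ge0$ if $m\notin\mathcal R$. If $U(m,a)=0$, then $Q_m<0$ on an arc given by Lemma 4.1 for $(1,a)$ and small $\delta$. ∎

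**Theorem 4.3.** *There is a computable sequence of structured problems over $\mathbb K$, all of the same size, whose $m$-th member is solvable if and only if $m\notin\mathcal R$.*

*Proof.* Consider finitely many unknown analytic functions on $\mathbb D$, each with prescribed value and derivative at $0$. Require finitely many Hermitian matrices, with entries affine in the unknowns and their conjugates, to be positive semidefinite on $\mathbb D$. Taking the direct sum of these matrices turns such a system into a structured problem.

We may also use harmonic unknowns, with prescribed Fourier coefficients of index $0,\pm1$. Inequalities $|x|\le y$ and $|x|^2\le y$ are $2\times2$ conditions of the allowed kind. In any solution, all matrix entries have radial limits a.e., by Fatou's theorem. Below, every prescribed coefficient is $0$ unless stated otherwise.

*Products.* Let $x,y,u$ be affine expressions in the unknowns. Call $(x,y)$ *tight* if $y=|x|^2$ a.e. on $\mathbb T$. Introduce a complex harmonic unknown $v$ and a real harmonic unknown $t$ with a large prescribed mean, and require
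$$\begin{bmatrix}1&\bar x&u\\ x&y&v\\ \bar u&\bar v&t\end{bmatrix}\ge0.\tag{4.2}$$
If $(x,y)$ is tight, this forces $v=xu$ a.e. on $\mathbb T$. Conversely, (4.2) holds wherever $y=|x|^2$, $v=xu$ and $t\ge|u|^2$. Thus we can multiply by $x$, and likewise by $\bar x$.

Take an analytic unknown $\theta_1$ with $|\theta_1|\le1$ and $\theta_1'(0)=1$, so that $\theta_1=\zeta$. Using (4.2) with $y=1$, form $\theta_2=\theta_1\theta_1$ and $\tilde w_0=\theta_2\theta_2$.

*Positivity.* Let $R$ be a real-valued linear combination of terms, each of which is an affine expression times a product of first members of tight pairs and their conjugates. Introduce a real harmonic unknown $t'$ with a large prescribed mean. Form $\theta_2R$ and $\theta_2t'$ by repeated use of (4.2), always multiplying by $\theta_2$ first, and require
$$|\theta_2R-\theta_2t'|\le t'.$$
On $\mathbb T$ this says that $0\le R\le2t'$. We call this *imposing $R\ge0$*.

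*The system.* For $1\le j\le2k+2$, take analytic unknowns $\tilde\tau_j,\tilde w_j$ and a real harmonic unknown $y_j$, with $\tilde w_j(0)=1$ and $y_j(0)=2$. Put $\tilde\chi_j=\operatorname{Im}\tilde\tau_j$ and $y_j'=(17-15\tilde\chi_j)/8$. Require
$$|\tilde\chi_j|\le1,\qquad|\tilde\tau_j|^2\le y_j,\qquad|\tilde w_j|^2\le y_j'.$$
Using the pairs $(\tilde w_0,1)$, $(\tilde\tau_j,y_j)$ and $(\tilde w_j,y_j')$, impose
$$(\tilde\chi_j\pm1)\operatorname{Im}\tilde w_{j-1}\ge0,\qquad Q_m\big((\operatorname{Re}\tilde\tau_{2i+2})_i,(\operatorname{Im}\tilde w_{2i+2})_i\big)\ge0.$$
We first divide $Q_m$ by a positive integer so that its coefficients have modulus at most $1$. We form all monomials up to the common bound on the degree, so the size of the system does not depend on $m$.

Suppose that the system has a solution. We show by induction that $\tilde\tau_j=\tau_j$, $\tilde w_j=w_j$, and the corresponding pairs are tight. The pair $(\tilde w_0,1)$ is tight, and $\tilde w_0=w_0$ on $\mathbb T$. Given the assertion for $\tilde w_{j-1}$, the two sign conditions and $|\tilde\chi_j|\le1$ give $\tilde\chi_j=\chi_j$ a.e. As $\tilde\chi_j$ is bounded, $\tilde\tau_j=\tau_j$.

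Fatou's lemma gives $\int y_j\le2$, so $(\tau_j,y_j)$ is tight by (4.1). The bounded analytic function $\tilde w_j/w_j$ has modulus at most $1$ on $\mathbb T$ and value $1$ at $0$. Hence $\tilde w_j=w_j$, and $(w_j,y_j')$ is tight. This completes the induction. The last condition and Lemma 4.2 now give $m\notin\mathcal R$.

Conversely, let $m\notin\mathcal R$. On $\mathbb T$, put $\tilde\tau_j=\tau_j$, $\tilde w_j=w_j$ and $y_j=|\tau_j|^2$, and give every product its intended value. Let each $t$ be $|u|^2$ plus a constant. Let each $t'$ be a fixed sum of moduli of monomials that dominates $R$, plus a constant. All these functions lie in every $L^p$, $p<\infty$, and none depends on $m$. We can therefore choose the nonnegative constants successively so that the means of $t$ and $t'$ are integers. These are the prescribed means.

Each function other than $\theta_1$ is either a function of $\zeta^4$ or $\zeta^2$ times such a function. So all the remaining prescribed coefficients are correct. The matrix inequalities hold a.e. on $\mathbb T$, and hence they hold for the Poisson integrals on $\mathbb D$. ∎

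Combining Theorems 3.2 and 4.3, we obtain the main result.

**Theorem 4.4.** *There are a finite set $\Lambda\subset\mathbb B_2\cap\mathbb K^2$, an integer $s$, and a computable sequence of maps $W^{(m)}:\Lambda\to M_s(\mathbb K)$ such that $W^{(m)}$ extends to a Schur function on $\mathbb B_2$ if and only if $m\notin\mathcal R$.*

**Corollary 4.5.** *Solvability of matrix Pick problems on $\mathbb B_n$ with data over $\mathbb Q(i)$ is decidable for $n=1$. For every $n\ge2$ it is $\Pi^0_1$-complete, and in particular undecidable, even for one fixed set of nodes and one matrix size.*

*Proof.* For $n=1$, use (1). For $n\ge2$, the ball $\mathbb B_2$ is a retract of $\mathbb B_n$. Apply Theorem 4.4 to the halting set, together with Proposition 1.2. ∎

## 5. The scalar Carathéodory problem

Our passage from matrices to scalars requires interpolants that are analytic beyond the boundary. The functions of Section 4 are not, so we use a second encoding, with three parameters $t=(t_1,t_2,t_3)$.

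Let $\mathbb C^d=\mathcal E_0\oplus\mathcal E_1\oplus\mathcal E_2$. Call $S\subset M_d$ *graded* if $S=S_1\oplus S_2$, where the matrices in $S_j$ are supported on the $j$-th block superdiagonal. Call an analytic function $Y:\mathbb B_3\to S$ *admissible* if $I+2\operatorname{Re}Y\ge0$.

**Lemma 5.1.** *There are $d$ and $C$ such that, from $m$ and $D'\ge2$, one can compute a graded subspace $S\subset M_d$ and an $S$-valued polynomial, both over $\mathbb K$, with the following properties.*

(i) *If $m\notin\mathcal R$, the polynomial is the $D'$-jet of an admissible function that is analytic and bounded by $C$ on $3\mathbb D^3$.*

(ii) *If $m\in\mathcal R$, no admissible function has the same $2$-jet as the polynomial.*

*Proof.* We first describe the machine of Section 1 by linear equations for analytic functions on $\mathbb B_3$. Let $\mu=2^m$ and $\delta=C_0^{-\mu}$, where $C_0$ is a large fixed integer. Require that $f$ depend only on $t_1$, that $\tilde f$ depend only on $t_2$, and that
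$$f-\tilde f=(t_1-t_2)f_1,\qquad f-2^\mu\tilde f=(t_1-2t_2)f_2,\qquad f-\delta=(2t_1-1)f_3.$$
These say that $f(2s)=2^\mu f(s)$ near $0$ and $f(1/2)=\delta$. Thus $f=\delta(2t_1)^\mu$.

For each state $q$, take an unknown $a_q$. If $q$ tests counter $i$, require $a_q=a_q'+t_ia_q''$, with $a_q'$ independent of $t_i$. Attach $a_q'$ to the zero branch out of $q$, and $a_q''$ to the other branch. If $q$ increments counter $i$, attach $t_ia_q$ to the branch out of $q$. For each state $r$, require
$$a_r=\frac{t_3}{20}\sum(\text{functions attached to branches into }r),$$
with $f$ added on the right when $r$ is the initial state. Comparing powers of $t_3$ shows that the unique solution is
$$a_q=2^\mu\delta\sum t_1^{c_1(j)}t_2^{c_2(j)}(t_3/20)^j.$$
The sum is over the times $j$ at which the machine is in state $q$, and $c_1(j),c_2(j)$ are the counters at time $j$.

Since $c_1(j)+c_2(j)\le\mu+j$, all the unknowns are analytic on $3\mathbb D^3$, and uniformly small there if $C_0$ is large. They have real Taylor coefficients. Add the equation $a_{\rm halt}=0$. The system is then solvable if and only if $m\notin\mathcal R$.

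Next we express it by matrix inequalities. Let $P(t,\bar t)\ge0$ be a matrix polynomial over $\mathbb K$ of degree at most $2$ in $t$ and in $\bar t$. For small rational $c>0$, the coefficient matrix of $\frac14(1+|t|^2+|t|^4)I-cP$ is positive definite. So this polynomial is $T'^*T'$, with $T'$ a polynomial in $t$ over $\mathbb K$ of degree at most $2$ (compare [CD]). Put $T=\begin{bmatrix}I/2\\ T'\end{bmatrix}$, so that $I-T^*T=cP$ on $\partial\mathbb B_3$. For an analytic column $a$ and an analytic row $v$, consider
$$\begin{bmatrix}I&\hat a&T\\ \hat a^*&1&v\\ T^*&v^*&I\end{bmatrix}\ge0,\qquad\hat a=\begin{bmatrix}2a\\0\end{bmatrix}.\tag{5.1}$$
Taking Schur complements, we see that (5.1) implies
$$(v-a^*)^*(v-a^*)\le I-T^*T.$$
Conversely, suppose that $a,v$ are continuous up to the sphere, and that $|a|\le1/4$ and $(v-a^*)^*(v-a^*)\le cP/2$ there. Then (5.1) holds on the sphere, and by harmonicity in the ball. We use this in two ways.

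*Multiplication by monomials.* For each unknown $x$, introduce a row of unknowns $v=(x_\alpha)_{|\alpha|\le2}$ with $x_0=x$. Take $a=0$ and $P=[\bar t^\alpha t^\beta]_{\alpha,\beta}$. Then (5.1) forces $x_\alpha-t^\alpha x\to0$ at the sphere, so $x_\alpha=t^\alpha x$.

*Independence of $t_i$.* Take $a=v=x$ and $P=\sum_{j\ne i}(\operatorname{Im}t_j)^2$. When the other two variables are real, (5.1) forces $\operatorname{Im}x\to0$ at the boundary of the disc in the variable $t_i$. So $x$ is constant on these discs, and $\partial x/\partial t_i=0$ by the identity theorem.

In both cases the small functions found above satisfy the converse condition.

Finally, introduce unknowns $e,y_0,y_1,y_2$ of norm at most $1$, whose $2$-jets are to be $1,1,t,t\otimes t$. By (1.1), applied on lines through $0$, they are then equal to these jets. Replace each $T$ by the corresponding linear function of $y_0,y_1,y_2$, and replace the constant $\delta$ by $\delta e$. The norm conditions have the block form (5.1), with $e$ in place of $\hat a$, or $y_j$ in place of $T$, and the other blocks above the diagonal zero.

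The equations are now homogeneous linear relations, with constant coefficients, among the unknowns on the first superdiagonal. Let $S$ consist of the strictly upper triangular parts of the direct sum of all our matrices, as the unknowns range over constants satisfying these relations. Then $S$ is graded, and $d$ does not depend on $m$.

Run the machine for $D'$ steps. If it has not halted, this determines the $D'$-jets of all the functions above, and they define the required $S$-valued polynomial. If it has halted, take the constant polynomial with $y_0=2$ and all other unknowns zero. ∎

**Lemma 5.2.** *There are $D$ and $C$ such that, from $m$ and $D'\ge D$, one can compute a matrix polynomial over $\mathbb K$ on $\mathbb C^2\times\mathbb C^3$, of a fixed size, with the following properties.*

(i) *If $m\notin\mathcal R$, it is the $D'$-jet of a Schur function on $\mathbb B_2\times\mathbb B_3$ that is analytic and bounded by $C$ on $3\mathbb D^5$.*

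(ii) *If $m\in\mathcal R$, no Schur function on $\mathbb B_2\times\mathbb B_3$ has the same $D$-jet.*

*Proof.* Take $S$ from Lemma 5.1, a basis $C_i$ of contractions over $\mathbb K$, and a rational $0<\eta\le1$ with $\eta|x|\le\|\sum x_iC_i\|$. Use Section 3 with $A_0=\eta I$, $\kappa=1$ and $\psi=1$. For an $S$-valued function $Y=Y_1+Y_2$, let $h_j(t)$ be the coordinate vector of $\eta Y_j(t)$, so that $|h_j|\le\|Y_j\|$. Set
$$g=\big[I,\ \varepsilon z_2^b\big(h_1(t)+z_1^bh_2(t)\big)\otimes I\big].$$
We output the $D'$-jet of $F_g$ for the polynomial $Y$ of Lemma 5.1, bordered by zeros to a fixed size. Put $D=2N+2b+2$.

Let $\Delta_\theta$ act as $e^{ij\theta}$ on $\mathcal E_j$. Then $\Delta_\theta Y_j\Delta_\theta^*=e^{-ij\theta}Y_j$. If $Y$ is admissible, it follows that $L(\zeta h_1+\zeta^2h_2)\ge0$ for $\zeta\in\mathbb T$, and hence for $\zeta\in\mathbb D$. By (1.2), $|h_j|\le1$ on $\mathbb B_3$. Propositions 3.1(i) and 2.2(i), applied for each $t$, give (i). The bound is uniform in $m$ because the coefficients of $B$ are uniformly bounded, by the proof of Lemma 2.1.

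For (ii), suppose that a Schur function $\begin{bmatrix}F'\\ \Gamma\end{bmatrix}$ has the same $D$-jet as $F_g$. Take homogeneous parts in $z$ only. For $z\in\mathbb S$ and $x\in\ker B(z)$, the function $t\mapsto F'_{[2N]}(z,t)x$ attains its largest possible norm at $t=0$, so it is constant.

By Proposition 2.2(ii), $\Gamma=\tilde gB$ with $\tilde g(\cdot,t)\prec W$. Multiplication by $B$ is injective, so the Taylor coefficients of $\tilde g$ in $z$ are analytic in $t$, and $\tilde g$ and $g$ have the same $(2b+2)$-jet. The Schur function $\tilde g(0,t)$ equals $[I,0]$ at $t=0$, hence for all $t$.

Proposition 3.1(ii) now gives $X(\zeta,t)=\sum_{j\ge1}X_j(t)\zeta^j\in S$ with $I+2\operatorname{Re}X\ge0$, where $X_1,X_2$ have the same $2$-jets as $Y_1,Y_2$. Let $\tilde Y_j$ be the $S_j$-component of $X_j$. The mean of $\Delta_\theta X(re^{i\theta},t)\Delta_\theta^*$ over $\theta$ is $r\tilde Y_1+r^2\tilde Y_2$. Letting $r\to1$, we see that $\tilde Y_1+\tilde Y_2$ is admissible. Hence $m\notin\mathcal R$. ∎

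**Theorem 5.3.** *There are $n$ and $D$ such that, from $m$ and $D'\ge D$, one can compute a scalar polynomial $p=O(|z|^2)$ on $\mathbb C^n$, over $\mathbb K$, with the following properties.*

(i) *If $m\notin\mathcal R$, then $p$ is the $D'$-jet of a Schur function on $\mathbb B_n$.*

(ii) *If $m\in\mathcal R$, then no Schur function on $\mathbb B_n$ has the same $D$-jet as $p$.*

*In particular, the scalar Carathéodory problem on $\mathbb B_n$ is undecidable for all sufficiently large $n$.*

*Proof.* Give $M_4$ the Hilbert–Schmidt norm $|Z|$, and put
$$\Omega=\{\|2Z\|<1\},\qquad\mathcal X=\{Z:2Z\text{ is unitary}\},\qquad\Delta=\det2Z.$$
Then $\mathcal X$ lies in the unit sphere and is the Shilov boundary of $\Omega$. Put $z$ in the first two rows of the first column of $2Z$, and $t$ in the last three columns of the third row. This makes $\mathbb B_2\times\mathbb B_3$ a linear retract of $\Omega$.

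Let $F$ be a matrix function of $(z,t)$, regarded as a function of $Z$. For a small rational $\varepsilon>0$ and $\alpha=1-\varepsilon$, define
$$\hat F=\begin{bmatrix}0&F\\0&0\end{bmatrix},\qquad\Phi=(\alpha I+\hat F)(I+\alpha\hat F)^{-1}=\alpha I+(1-\alpha^2)\hat F,$$
$$G=\Delta I-\frac12\begin{bmatrix}\Delta I\\ I\end{bmatrix}(I-\Phi)\begin{bmatrix}I&\Delta I\end{bmatrix},\qquad f(Z,x,y)=\Delta+4x^TG(Z)y.\tag{5.2}$$
Where $|\Delta|=1$, the matrix $G$ is unitarily equivalent to $\Delta(I\oplus\Phi)$. Let $n$ be the number of coordinates of $(Z,x,y)$. Let $p$ be the $D'$-jet of $f$ when $F$ is the polynomial of Lemma 5.2. Increase the integer $D$ of that lemma by $10$.

(i) Let $F$ be the function in Lemma 5.2(i). Then $\|G\|\le1$ on $\mathcal X$. For $|Z|\le1$, put $r=\operatorname{dist}(Z,\mathcal X)\le2$ and $\delta=1-|Z|^2\le2r$. We have
$$\|G\|\le|\Delta|+C\varepsilon r.$$
Near $\mathcal X$ this holds because $G/\Delta$ has Lipschitz constant $O(\varepsilon)$. Elsewhere it holds because $G-\Delta I=O(\varepsilon)$.

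Let $s_1,\dots,s_4$ be the singular values of $2Z$. The inequality $s\le e^{s-1}$ gives
$$|\Delta|(1+2\delta)=s_1s_2s_3s_4\Big(3-\frac12\sum s_i^2\Big)\le\exp\Big(-\frac12\sum(s_i-1)^2\Big)=e^{-2r^2}.$$
On $\mathbb B_n$ we have $2|x||y|\le\delta$. Therefore
$$|f|\le|\Delta|+2\delta\|G\|\le e^{-2r^2}+4C\varepsilon r^2\le1$$
for a sufficiently small $\varepsilon$, independent of $m$ and $D'$.

(ii) Let $\tilde f$ be a Schur function with the same $D$-jet as $p$. Let $4\tilde G(Z)$ be the matrix of mixed derivatives $\partial_{x_i}\partial_{y_j}\tilde f(Z,0,0)$. We claim that $\tilde G$ is a Schur function on $\Omega$.

For $0<\varrho<1$, put $\tilde f_\varrho=\sum\varrho^{|j-4|}\tilde f_{[j]}$. This is an average, against the Poisson kernel, of unimodular multiples of rotations of $\tilde f$. So it is a Schur function, and it is analytic across the sphere. Define $\tilde G_\varrho$ from $\tilde f_\varrho$ as above.

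Let $Z\in\mathcal X$. By Lemma 1.1, $\tilde f(\zeta Z,0,0)=\zeta^4\Delta(Z)$, and the same holds for $\tilde f_\varrho$. For unit vectors $x,y$, the mean over $\theta$ of
$$\tilde f_\varrho\big(\sqrt{1-\delta}\,Z,\ \sqrt{\delta/2}\,e^{i\theta}x,\ \sqrt{\delta/2}\,e^{-i\theta}y\big)$$
is $\Delta(Z)(1-2\delta)+2\delta\,x^T\tilde G_\varrho(Z)y+O(\delta^2)$. Its modulus is at most $1$, so $\|\tilde G_\varrho(Z)\|\le1$. This bound passes from $\mathcal X$ to $\Omega$, and the claim follows as $\varrho\to1$.

The function $G$ satisfies
$$(G-\Delta I)\begin{bmatrix}\Delta I\\ -I\end{bmatrix}=0,\qquad\begin{bmatrix}I&-\Delta I\end{bmatrix}(G-\Delta I)=0.\tag{5.3}$$
On each disc $\mathbb DZ$ with $Z\in\mathcal X$, the Schur function $2^{-1/2}\tilde G\begin{bmatrix}\Delta I\\-I\end{bmatrix}$ has the same $8$-jet as $2^{-1/2}\Delta\begin{bmatrix}\Delta I\\-I\end{bmatrix}$, which has degree $8$ and is isometric on $\mathbb T$. By Lemma 1.1 they are equal. The same argument applies to the row. These discs form a set of uniqueness, so $\tilde G$ satisfies (5.3).

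Consequently $\tilde G$ has the form (5.2), with $\Phi$ replaced by the analytic function $\tilde\Phi=I+2\tilde G_{21}$. On each of the discs, $\tilde\Phi$ is bounded and has contractive boundary values, by the remark after (5.2). So $\tilde\Phi$ is a Schur function on $\Omega$.

The Schur function $(\tilde\Phi-\alpha I)(I-\alpha\tilde\Phi)^{-1}$ has the same $(D-2)$-jet as $\hat F$. Restrict its upper right corner to $\mathbb B_2\times\mathbb B_3$. Lemma 5.2(ii) gives $m\notin\mathcal R$. ∎

## 6. The scalar Pick problem

It remains to replace Taylor coefficients by values at distinct nodes. We place the nodes on a singular analytic disc, along which every interpolant is forced to be a given Blaschke product. The construction is modelled on Lempert's stationary discs and their dual maps [L].

**Proposition 6.1.** *Given $n$ and $D\ge2$, there are integers $K\ge D$ and $L$, and an algorithm, with the following property. To each polynomial $p=O(|z|^2)$ on $\mathbb C^n$ over $\mathbb K$, of degree at most $K$, the algorithm assigns a scalar Pick problem on $\mathbb B_{n+2}$, with $L+1$ nodes and algebraic data, such that:*

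(i) *if $p$ is the $K$-jet of a Schur function on $\mathbb B_n$, then the problem is solvable;*

(ii) *if the problem is solvable, then some Schur function on $\mathbb B_n$ has the same $D$-jet as $p$.*

*Proof.* Put
$$a=(D+1)^{n+1},\qquad K=4a(a+1),\qquad j=2K,\qquad L=j(2a+1).$$
If a coefficient of $p$ exceeds $n^K$ in modulus, then $p$ is not the jet of a Schur function, and we output an unsolvable problem. Otherwise all the constants below depend only on $n$ and $D$.

Let $e_i=(D+1)^n+(D+1)^{i-1}$ and $v(\zeta)=\delta(\zeta^{e_1},\dots,\zeta^{e_n})$, where $\delta>0$ is a sufficiently small fixed rational number. The numbers $\sum\alpha_ie_i$ with $|\alpha|\le D$ are distinct and less than $a$. Those with $|\alpha|>D$ are at least $a$. Hence
$$f\circ v\ \bmod\zeta^a\quad\text{determines the }D\text{-jet of }f.\tag{6.1}$$

*The disc.* For a polynomial $q$ of degree at most $L$, let $q^\#(\zeta)=\zeta^L\overline{q(1/\bar\zeta)}$. Brackets denote the $(K-1)$-jet, and a dot denotes the bilinear scalar product. Define
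$$N=\zeta^L+[p\circ v],\qquad M=N^\#,$$
$$q_0=v+\frac{[\nabla p\circ v]^\#}{2j},\qquad Q=1+\frac{[v\cdot(\nabla p\circ v)]^\#}{2j}.$$
We seek scalar polynomials $q_1,q_2$ such that $q=(q_0,q_1,q_2)$ satisfies
$$q\cdot q^\#=QQ^\#,\qquad 2j\,(q'\cdot q^\#-Q'Q^\#)=N'M-NM'.\tag{6.2}$$
On $\mathbb T$ these equations read
$$|q_1|^2+|q_2|^2=R_0,\qquad\zeta(q_1'\bar q_1+q_2'\bar q_2)=R_1,\tag{6.3}$$
where
$$R_0=|Q|^2-|q_0|^2,\qquad R_1=\zeta(Q'\bar Q-q_0'\cdot\bar q_0)+\frac{\zeta(N'\bar N-M'\bar M)}{2j}.$$
Since $|N|=|M|$, we have $\operatorname{Im}R_1=-\frac12\partial_\theta R_0$, where $\zeta=e^{i\theta}$. So the imaginary part of the second equation in (6.3) follows from the first.

Modulo $\zeta^K$ we have
$$M\equiv Q\equiv1,\quad N\equiv p\circ v,\quad q_0\equiv v,\quad 2jq_0^\#\equiv\nabla p\circ v,\quad 2jQ^\#\equiv v\cdot(\nabla p\circ v).$$
With the chain rule, this gives $\zeta^LR_0\equiv\zeta^LR_1\equiv0$. It follows that the real trigonometric polynomials $R_0$ and $\operatorname{Re}R_1=R_1+\frac i2\partial_\theta R_0$ have degree at most $L-K$. They equal $1+O(\delta)$ and $a+\frac12+O(\delta)$, respectively.

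Put
$$q_1=2^{-1/2}\zeta^a(1+x_1),\qquad q_2=2^{-1/2}\zeta^{a+1}(1+x_2),$$
where $x_1,x_2$ are polynomials of degree at most $L-K$ that are real at $0$. The real parts of the left sides of (6.3) define a map between real spaces of equal dimension. At $x=0$ its value is $(1,a+\frac12)$, and its derivative is
$$(x_1,x_2)\mapsto\Big(\operatorname{Re}(x_1+x_2),\ \operatorname{Re}\big(ax_1+(a+1)x_2+\tfrac12\zeta(x_1+x_2)'\big)\Big).$$
This derivative is injective. By the inverse function theorem, (6.3) has a unique solution in a fixed small ball, and $x=O(\delta)$. The equations have rational coefficients, so the solution is algebraic and can be computed [T].

Set $\gamma=(\gamma_0,\gamma_1,\gamma_2)=q/Q$, $B=N/M$ and $\tilde\gamma=2jQq^\#/M^2$. These functions are analytic on $|\zeta|\le3$, and $B$ is a Blaschke product of degree $L$. By (6.2),
$$B'=\tilde\gamma\cdot\gamma',\qquad\text{and on }\mathbb T,\quad|\gamma|=1,\quad\bar B\tilde\gamma=2j|Q/M|^2\,\bar\gamma.\tag{6.4}$$
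The function $\gamma_2/\gamma_1=\zeta(1+O(\delta))$ is bi-Lipschitz on $|\zeta|\le2$. Choose $L+1$ distinct rational points $\zeta_i\in(0,1)$. Our Pick problem has the distinct nodes $\gamma(\zeta_i)$ and the values $B(\zeta_i)$.

*Proof of* (ii). A solution $F$ satisfies $F\circ\gamma=B$. Since $\gamma\equiv(v,0,0)$ modulo $\zeta^a$, we get $F(v,0,0)\equiv p\circ v$ modulo $\zeta^a$. Now apply (6.1) to $F(\cdot,0,0)$.

*Proof of* (i). Use coordinates $(z,w)\in\mathbb C^n\times\mathbb C^2$. Let $\gamma^0=2^{-1/2}(0,\zeta^a,\zeta^{a+1})$ and $\Gamma=\gamma^0(\mathbb T)$. For a small fixed $\eta>0$, define the polynomial
$$P(w)=(2w_1w_2)^j\big(1+\eta(\mu-2+\mu^{-1})\big),\qquad\mu=\sqrt2\,w_1^{a+1}/w_2^a.$$
On $\mathbb S$, near the torus $|w_1|=|w_2|$, write $\mu=e^{y+i\theta}$. Then
$$|P|\le(1-cy^2)\big(1-\eta(2-2\cos\theta)+C\eta y^2\big).$$
Away from the torus, $|P|\le1-c$. The circle $\Gamma$ is given by $\mu=1$, so $1-|P|\ge c\operatorname{dist}(\cdot,\Gamma)^2$ on $\mathbb S$. By the Schwarz lemma, $|P|\le|w|^4$ on $\mathbb B_2$. A convex combination of these two estimates gives
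$$|w|^2-|P(w)|\ge c\operatorname{dist}((z,w),\Gamma)^2\quad\text{on }\partial\mathbb B_{n+2}\text{ near }\Gamma.\tag{6.5}$$
Also, $P\circ\gamma^0=\zeta^L$ and $\nabla P\circ\gamma^0=2j(\gamma^0)^\#$.

Let $f$ be a Schur function on $\mathbb B_n$ with $K$-jet $p$. Then $|f|\le|z|^2$. Put
$$\beta=B-(f+P)\circ\gamma,\qquad\tilde\beta=(\tilde\beta_0,\tilde\beta_1,\tilde\beta_2)=\tilde\gamma-\nabla(f+P)\circ\gamma.$$
Both are $O(\delta)$ on $|\zeta|\le3$, and both vanish to order at least $K-a-1$ at $0$. Moreover, $\beta'=\tilde\beta\cdot\gamma'$.

We extend these errors off the disc. We have $\gamma_1=2^{-1/2}s^a$ with $s=\zeta(1+O(\delta))$. So, for $0<|w_1|<2$, the equation $\gamma_1(\zeta)=w_1$ has $a$ simple roots $r_i$ in $|\zeta|<2$. They satisfy $|r_i|\le C|w_1|^{1/a}$, and the points $\gamma_2(r_i)$ are at mutual distance at least $c|w_1|^2$.

Let $\varphi(z,w_1,\cdot)$ be the polynomial of degree less than $2a$ that has, at each $\gamma_2(r_i)$,
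$$\text{value}\quad\beta(r_i)+\tilde\beta_0(r_i)\cdot(z-\gamma_0(r_i))\qquad\text{and derivative}\quad\tilde\beta_2(r_i).$$
These data are $O(\delta|w_1|^{4a+2})$, and the Hermite basis polynomials are $O(|w_1|^{-4a})$. Hence $\varphi$ extends analytically to $2\mathbb D^{n+2}$, with
$$|\varphi|\le C\delta|w_1|^2.$$
By construction $\varphi\circ\gamma=\beta$, and the derivatives of $\varphi$ in $z$ and $w_2$ along $\gamma$ are $\tilde\beta_0$ and $\tilde\beta_2$. The chain rule shows that its derivative in $w_1$ is $\tilde\beta_1$. Thus $F=f+P+\varphi$ satisfies
$$F\circ\gamma=B,\qquad\nabla F\circ\gamma=\tilde\gamma.$$

It remains to show that $|F|\le1$. On the sphere near $\Gamma$, (6.5) gives $1-|f+P|^2\ge c\operatorname{dist}(\cdot,\Gamma)^2$. So the Hessian of $|f+P|^2$ is uniformly negative definite in the directions normal to $\Gamma$. The third derivatives are uniformly bounded there, because $z$ is near $0$.

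The function $|F|^2$ differs from $|f+P|^2$ by $O(\delta)$ in $C^3$ near $\Gamma$, and $\gamma(\mathbb T)$ is $O(\delta)$-close to $\Gamma$ in $C^1$. By (6.4), the restriction of $|F|^2$ to the sphere equals $1$ and is critical along $\gamma(\mathbb T)$. Taylor's formula therefore gives $|F|\le1$ on the sphere in a neighborhood of $\Gamma$ that does not depend on $\delta$ or $f$.

On the rest of the sphere, where $w\ne0$,
$$1-|f|-|P|\ge|w|^2-|P|\ge c|w|^2\ge|\varphi|.$$
The middle inequality follows from $|P|\le|w|^4$ when $|w|\le1/2$, and from compactness when $|w|\ge1/2$. By the maximum principle in $w$, $F$ is a Schur function, and it solves the Pick problem. ∎

Apply Proposition 6.1 to the polynomials of Theorem 5.3, with $D'=K$, and use Proposition 1.2.

**Theorem 6.2.** *There are integers $n_0$ and $k$, and a computable sequence of scalar $k$-point Pick problems on $\mathbb B_{n_0}$ with algebraic data, whose $m$-th member is solvable if and only if $m\notin\mathcal R$. Consequently, for all sufficiently large $n$, solvability of the scalar Nevanlinna–Pick problem in $H^\infty(\mathbb B_n)$ is $\Pi^0_1$-complete, and hence undecidable.*
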